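\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\allowdisplaybreaks

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\gothg}{{\mathfrak g}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\LA}{\langle}
\newcommand{\RA}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The Atiyah-Jones conjecture]{Yang-Mills flow and the Atiyah-Jones conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Atiyah-Jones conjecture holds up to an arbitrarily small amount of Yang-Mills energy, on every closed oriented Riemannian four-manifold and for every compact simple structure group. If the metric has half-positive isotropic curvature, the conjecture holds exactly. The proof combines Yang-Mills flow with a convexity property of the weighted energy.
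\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $P \to M$ be a principal $G$-bundle over a closed, connected, oriented Riemannian four-manifold, with $G$ compact, connected and simple. Denote by $\cA$ the affine space of smooth connections on $P.$ The \emph{charge}
$$k = \int_M \left( |F_A^-|^2 - |F_A^+|^2 \right) dV$$
is independent of $A \in \cA.$ We scale the metric on $\gothg$ so that the charges of bundles over $S^4$ are exactly the integers. The Yang-Mills functional is then $\frac12 \int |F_A|^2 \, dV = \frac{k}{2} + \cE(A),$ where
$$\cE(A) = \int_M |F_A^+|^2 \, dV.$$
This paper concerns the topology of the sublevel sets $\cA^a = \{ \cE \leq a \}.$ The lowest one, $\cA^0,$ is the space of instantons. Waldron \cite{lte} has shown that the gradient flow
\begin{equation}\tag{YM}
\frac{\partial A}{\partial t} = - D_A^* F_A
\end{equation}
never develops a singularity in finite time. It can therefore be applied to whole families of connections, as Morse theory requires.

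The central prediction of this Morse theory goes back to Atiyah and Jones \cite{aj}. Let $\cB$ and $\cB^a$ be the quotients of $\cA$ and $\cA^a$ by the based gauge group. Thus $\cB^0$ is the framed moduli space, and $\cB$ has the weak homotopy type of a component of $\mathrm{Map}_*(M,BG).$ The \emph{Atiyah-Jones conjecture} asserts that $\cB^0 \to \cB$ is an isomorphism on homotopy groups in a range of degrees which tends to infinity with $k.$ Equivalently, $\cA^0$ is $q$-connected once $k$ is large in terms of $q.$

The original case, $G = SU(2)$ on the round $S^4,$ was proved by Boyer, Hurtubise, Mann, and Milgram \cite{bhmm}. Other classical groups were treated by Kirwan \cite{kirwan} and Tian \cite{tian}, ruled surfaces by Hurtubise and Milgram \cite{hm}, and rational surfaces by Gasparim \cite{gasparim}. All of these arguments use an algebraic description of the moduli space. See \cite{bgr, donsurvey} for surveys.

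The variational approach is due to Taubes. On $S^4,$ he showed that non-minimal critical points have large index \cite{taubesindex} and that the moduli spaces are connected \cite{taubesconn}, for $SU(2)$ and $SU(3).$ Dayaprema and Waldron \cite{dw} recently simplified the second proof by means of (YM). For arbitrary $M,$ Taubes \cite{taubesstable} proved the conjecture in the direct limit $k \to \infty$: a given relative homotopy class dies after sufficiently many instantons are glued in. The number required depends on the class, so this does not bound the topology of $\cA^a$ at any fixed charge.

Our main result concerns a fixed charge and an arbitrary metric.

\begin{thm}\label{mainthm}
Given $q \in \N$ and $a, \gamma > 0,$ there exists $k_0 = k_0(M,G,q,a,\gamma)$ as follows. If $k \geq k_0,$ then $\cA^a$ is nonempty, and every map $S^i \to \cA^a$ with $0 \leq i \leq q$ is null-homotopic in
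$$\left\{ \cE < a + k^{\gamma - 1} \right\}.$$
\end{thm}

\noindent In particular, a connection in $\cA^a$ can be deformed to an almost minimizing one along a path on which the energy stays below $a + k^{\gamma - 1}.$ Any local minimum or infinite-time singularity that traps the flow in this range is therefore very shallow. Passing to the quotient gives the Atiyah-Jones conjecture up to an arbitrarily small amount of energy.

\begin{cor}\label{maincor}
Let $0 < a < b,$ and let $k$ be sufficiently large. Every map from a finite CW pair $(K,L)$ of dimension at most $q + 1$ to $(\cB, \cB^a)$ is homotopic, relative to $L,$ to a map into $\cB^b.$ For $i \leq q,$ the image of $H_i(\cB^a) \to H_i(\cB^b)$ is carried isomorphically onto $H_i(\cB).$
\end{cor}

For a general metric, we make no claim about the level $a = 0$ itself. That level can be reached when $M$ has \emph{half-positive isotropic curvature}, meaning that
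\begin{equation}\label{halfpic}
\frac{\mathrm{Scal}}{3} - 2 W^+ > 0 \quad \text{on } \Lambda^+.
\end{equation}

\begin{thm}\label{ajthm}
Suppose that some metric in the conformal class of $M$ satisfies (\ref{halfpic}). Then the Atiyah-Jones conjecture holds on $M$ for every $G.$ That is, for $k \geq k_0(M,G,q),$ the space $\cA^0$ is $q$-connected, and $\cB^0 \to \cB$ is an isomorphism on $\pi_i$ and $H_i$ for $i \leq q.$
\end{thm}

\noindent Condition (\ref{halfpic}) is open, and it holds whenever $W^+ = 0$ and $\mathrm{Scal} > 0.$ Theorem \ref{ajthm} therefore applies to nonempty open sets of metrics on $S^4,$ on connected sums of copies of $S^1 \times S^3,$ and on connected sums of copies of $\overline{\mathbb{CP}}{}^2$ (see LeBrun \cite{lebrun}).

Both theorems follow from a min-max statement, Proposition \ref{minmaxprop}. Its main ingredient is Theorem \ref{extractthm}, which says that a bubble can be split off from any connection of large charge and bounded $\cE,$ by a local deformation of very small cost. The bubble is used in \S \ref{insertsection} to lower the energy. The necessary facts about (YM) are collected in \S \ref{epssection}, and two auxiliary estimates are proved in the Appendix. No previously known case of the conjecture is used.

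We begin in \S \ref{identitysection} with the basic second-variation formula. An outline of the argument follows in \S \ref{idea}.

\section{Variational identities}\label{identitysection}

Write
$$m_A(U) = \int_U |F_A|^2 \, dV, \qquad m_A^+(U) = \int_U |F_A^+|^2 \, dV, \qquad Q_A = |F_A^-|^2 - |F_A^+|^2.$$
We call $m_A(U)$ the energy in $U.$ Both $m_A$ and $m_A^+$ are conformally invariant, and $Q_A \, dV = - \LA F_A \wedge F_A \RA$ does not involve the metric. We put $\Delta = \mathrm{div} \, \mathrm{grad}$ and $\| \cdot \|_p = \| \cdot \|_{L^p}.$ The symbol $\zeta_s$ denotes a standard cutoff equal to one on $B_s$ and supported in $B_{2s}.$

Let $\cD_A = (D_A^*, \sqrt{2} D_A^+),$ acting on $\gothg_P$-valued 1-forms. For a 1-form $b$ and a self-dual 2-form $u,$ the Weitzenb\"ock formulae are
\begin{align}
\label{weitz1} \cD_A^* \cD_A b & = \nabla^* \nabla b + Rm \, \# \, b + F \, \# \, b \\
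\label{weitz2} 2 D_A^+ D_A^* u & = \nabla^* \nabla u + \left( \tfrac13 \mathrm{Scal} - 2W^+ \right) u + F^+ \# \, u.
\end{align}
The symbol of $\cD_A$ is $\sigma(\xi) b = (- \iota_\xi b, \sqrt2 (\xi \wedge b)^+).$ Expanding the inner product gives
\begin{equation}\label{symbol}
\LA \sigma(\xi) b, \sigma(\eta) b' \RA = \LA \xi, \eta \RA \LA b, b' \RA + 2 \LA \xi \wedge \eta, \LA b \wedge b' \RA^- \RA.
\end{equation}

Let $J_0 = 1,$ and let $J_1, J_2, J_3$ be the almost complex structures defined by a local oriented orthonormal frame of $\Lambda^+.$ The average of $J_\alpha \otimes J_\alpha$ over $\alpha = 0, \ldots, 3$ is the projection of $T^*M \otimes T^*M$ onto $\R g \oplus \Lambda^-.$ Averaging a second variation in this way is an idea of Bourguignon and Lawson \cite{bl} and of Taubes \cite{taubesindex}. We apply it to a weighted energy.

\begin{lemma}\label{hessianlemma}
Let $\Omega$ be an oriented Riemannian four-manifold, and let $r > 0$ and $\chi$ be functions on $\Omega,$ with $\chi$ smooth. Suppose that
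$$|\nabla J_\alpha| \leq \delta / r, \qquad |d\chi| \leq C/r, \qquad \Delta \chi \geq \varepsilon / r^2.$$
For $\kappa > 0,$ put
\begin{equation}\label{Phidef}
\Phi(A) = m_A^+(\Omega) - \kappa f(A), \qquad f(A) = \int_\Omega \chi \, Q_A \, dV.
\end{equation}
Let $b$ be a compactly supported 1-form with $\| b / r \|_2 = 1$ and $\| \cD_A b \|_2 \leq \delta.$ Then for some $\alpha,$ the coefficient of $t^2$ in the polynomial $\Phi(A + t J_\alpha b)$ is at most
$$C \delta^2 - \kappa \left( \frac{\varepsilon}{4} - C \delta \right).$$
\end{lemma}
\begin{proof}
The coefficient of $t^2$ in $m^+_{A + tb}(\Omega)$ is $\| D^+ b \|_2^2 + \int \LA F^+, [b \wedge b] \RA.$ Replace $b$ by $J_\alpha b$ and average over $\alpha.$ The second term drops out. The right-hand side of (\ref{symbol}) is invariant under $J_\alpha,$ so $\| \cD (J_\alpha b) \|_2 \leq C \delta,$ and the first term is at most $C \delta^2.$

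By the Chern-Simons formula,
\begin{equation}\label{fexpansion}
f(A + tb) - f(A) = \int d\chi \wedge \left( 2t \LA b \wedge F \RA + t^2 \LA b \wedge D b \RA + \frac{t^3}{3} \LA b \wedge [b \wedge b] \RA \right).
\end{equation}
Terms containing $\nabla J_\alpha$ contribute $O(\delta)$ to the averaged coefficient of $t^2.$ By (\ref{symbol}), the remaining terms give
\begin{align*}
\int \sum_i \LA d\chi \wedge e^i, \LA b \wedge \nabla_i b \RA^- \RA & = \frac12 \int \LA \sigma(d\chi) b, \cD b \RA - \frac14 \int \LA d\chi, d|b|^2 \RA \\
& \geq \frac14 \int |b|^2 \Delta \chi - C \delta \geq \frac{\varepsilon}{4} - C\delta. \qedhere
\end{align*}
\end{proof}

\subsection{Idea of the proof}\label{idea}
One would like to show that all critical points of $\cE$ at a positive level, including those at infinity, have large index. On a general manifold the difficulty is that the charge may lie where $F^+$ is extremely small, and then it has almost no effect on the Hessian. We use finite deformations instead.

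First we extract a bubble. Take a small region carrying energy about $N,$ a small power of $k.$ An index count gives forms $b$ supported there with $\cD b$ extremely small, so by Lemma \ref{hessianlemma}, $\Phi$ can be decreased. The weight $\chi$ has to be subharmonic. In the given metric, such a weight would drive the charge to the boundary of the region, where the index count fails. We therefore invert about an interior point. In the inverted metric there is a subharmonic weight which drives the charge away from the boundary, and $\Phi$ can be decreased until a bubble forms. The cost in $\cE$ is $O(N^7/k).$

Next we shrink the bubble, carry it to a place where $F^+$ is large, and expand it in a favorable orientation. The flow (YM) supplies such a place. This lowers $\cE$ by about $N^{10}/k,$ which is more than the cost.

There are many disjoint regions available for each operation, so both can be carried out over a family of connections, using different regions for neighboring parameters. This shows that a sphere which bounds a disk of bounded energy also bounds a disk of nearly optimal energy. To obtain a disk of bounded energy in the first place, we glue in many instantons, as in \cite{taubesstable}, and then cancel them one at a time.

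\section{$\epsilon$-regularity}\label{epssection}

From now on, fix $q,$ $a,$ an energy bound $E_0,$ and (without loss of generality) $0 < \gamma \leq 10^{-3}.$ Put
\begin{equation}\label{parameters}
N = k^{\gamma / 10}, \qquad \theta^2 = k^{\gamma - 1} = N^{10}/k.
\end{equation}
Constants $C, c > 0$ may depend on $M, G, q, a, E_0,$ and $\gamma,$ but not on $k$ or on the connection. We always take $k$ large, and $o(\cdot)$ refers to $k \to \infty,$ with the same uniformity.

\subsection{The flow}
By \cite[Corollary 1.2]{lte}, (YM) has a smooth solution for all time from any smooth initial connection. The solution depends continuously on the initial data (see \cite{dw}). Since $D^*F = 2 D^*F^+,$ we have $\partial_t F^+ = - 2 D^+ D^* F^+.$ By (\ref{weitz2}), the function $v = |F^+|$ is a weak solution of
\begin{equation}\label{vineq}
(\partial_t - \Delta) v \leq C (v^2 + v).
\end{equation}
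Note that $F^-$ does not appear. The usual $\epsilon$-regularity for (\ref{vineq}) provides $\epsilon_0, s_0, C_0 > 0,$ depending only on $M$ and $G,$ such that for $s \leq s_0,$
\begin{equation}\label{epsreg}
\sup_{\tau - s^2 \leq t \leq \tau} m^+_{A(t)}(B_s(x)) \leq \epsilon \leq \epsilon_0 \quad \Longrightarrow \quad v(x, \tau) \leq C_0 \sqrt{\epsilon} \, s^{-2}.
\end{equation}

\begin{prop}\label{ballprop}
There exists $\delta_0 > 0$ as follows. Let $A(t)$ solve (YM), with
$$\cE(A(0)) \leq E_0, \qquad \cE(A(1)) \geq a, \qquad \cE(A(0)) - \cE(A(1)) \leq \delta_0.$$
Then there is a ball $B_\mu,$ with $\mu \leq 2 s_0,$ such that $A = A(1)$ satisfies
\begin{equation}\label{goodball}
\sup_M |F_A^+| \leq C \mu^{-2}, \qquad m_A^+(B_\mu) \geq c.
\end{equation}
\end{prop}
\begin{proof}
Let $x$ be a maximum point of $v(\cdot, 1),$ and define $s$ by $v(x,1) = 2 C_0 \sqrt{\epsilon_0} \, s^{-2}.$ If $s \geq s_0,$ some ball of radius $s_0$ satisfies (\ref{goodball}), because $\cE(A) \geq a.$

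If $s < s_0,$ then by (\ref{epsreg}), $m^+_{A(t)}(B_s(x)) > \epsilon_0$ for some $t \in [1 - s^2, 1].$ We have
$$\left| \frac{d}{dt} \int \zeta_s^2 |F^+|^2 \right| = 2 \left| \int \LA D^*F, D^*(\zeta_s^2 F^+) \RA \right| \leq C \| D^*F \|_2^2 + \frac{C}{s} \| D^*F \|_2,$$
and $\int_0^1 \| D^*F \|_2^2 \, dt \leq \delta_0.$ Hence $m^+_{A}(B_{2s}(x)) \geq \epsilon_0 - C (\delta_0 + \sqrt{\delta_0}),$ and we may take $\mu = 2s.$
\end{proof}

The next result is a version of Waldron's convergence theorem \cite{instantons}; see also \cite{dw}. We recall the argument in order to check that $\epsilon_*$ does not depend on the charge.

\begin{prop}\label{retractprop}
If $M$ satisfies (\ref{halfpic}), there exists $\epsilon_* = \epsilon_*(M,G) > 0$ such that every solution of (YM) starting in $\cA^{\epsilon_*}$ converges smoothly to an instanton. The convergence is uniform over compact families.
\end{prop}
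\begin{proof}
Under (\ref{halfpic}), the inequality (\ref{vineq}) improves to $(\partial_t - \Delta) v \leq C v^2 - cv.$ By (\ref{epsreg}), $v \leq C \sqrt{\epsilon_*}$ for $t \geq 1.$ For small $\epsilon_*,$ the maximum principle gives $v \leq C e^{-ct}$ for $t \geq 1.$

The stress-energy tensor is bilinear in $F^+$ and $F^-.$ For $\chi \geq 0,$ the identity in \cite[\S 2]{lte} therefore gives
$$\frac{d}{dt} \int \chi |F|^2 \leq C e^{-ct} \| F \|_2 \| \nabla^2 \chi \|_2.$$
A logarithmic cutoff has $\| \nabla^2 \chi \|_2$ as small as we please. So for a compact family of initial data, there is a radius at which the energy of every ball stays small for all time. By \cite[Proposition 3.1]{lte}, all covariant derivatives of $D^*F$ then decay exponentially, uniformly over the family.
\end{proof}

\subsection{Necks}
We identify an annulus with a cylinder $[t_1, t_2] \times S^3$ using the logarithm of the radius. Lengths of annuli are measured in this coordinate, and a \emph{unit shell} is an annulus of length one. All conformal structures below are uniformly close to the standard one.

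By Corollary \ref{capcor}, a connection on a slice $S^3$ with $\int_{S^3} |F|^2 = e$ extends over a ball with energy at most $C \min (e, e^{3/4}).$ We call such an extension a \emph{cap}.

\begin{lemma}\label{necklemma}
For a sufficiently small constant $\epsilon_1 > 0,$ the following hold on any cylinder $U = [-L, L] \times S^3$ with $L \geq 2.$

\vspace{1mm}
\noindent $(a)$ If each unit shell has energy at most $\epsilon_1,$ then $m_A(U) \leq 2 m_A^+(U) + C.$

\vspace{1mm}
\noindent $(b)$ If $m_A(U) \leq \epsilon_1,$ then $A$ can be deformed within $[-1,1] \times S^3$ to a connection that is flat near $\{0\} \times S^3.$ Throughout the deformation, the energy in $[-1,1] \times S^3$ is at most $C ( m_A^+(U) + e^{-cL} ).$
\end{lemma}
\begin{proof}
$(a)$ In each of a sequence of consecutive unit shells, choose a slice with $e \leq C \epsilon_1$ and a cap for it. The region between two successive slices, together with their caps, is a connection on $S^4$ of energy less than one. Its charge is therefore zero. On summing, the contributions of the interior caps cancel, and we get $|\int_U Q_A| \leq C.$

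$(b)$ Let $h(s)$ be the energy in $[-s,s] \times S^3.$ We claim that $h \leq 2 m_A^+(U) + C h'.$ This is trivial if $h' \geq \epsilon_1,$ and otherwise it follows by capping both ends. Hence $h(1) \leq 2 m_A^+(U) + C e^{-cL}.$ On a smaller cylinder there is a gauge with $\| A \|_4^2 \leq C h(1),$ by \cite[\S 4.4]{donkron}. In this gauge use the path $(1 - t\beta) A,$ where $\beta$ is a cutoff equal to one near the middle slice.
\end{proof}

\subsection{Gluing}\label{gluesection}
Let $I$ be a connection on $S^4 = \R^4 \cup \{\infty\},$ and let $I_\lambda$ be its pullback by $y \mapsto y / \lambda.$ Choose frames for $T_xM,$ for $P_x,$ and for the bundle of $I$ at $\infty.$ In normal coordinates $y$ at $x$ and in radial gauges, define
$$A \#_\lambda I = (1 - \zeta_{\sqrt{\lambda}}) A + \zeta_{\sqrt{\lambda}/4} \, I_\lambda.$$
This equals $I_\lambda$ near $x,$ equals $A$ outside $B_{2 \sqrt{\lambda}},$ and is flat on a shell in between. Since $|A| = O(|y|)$ and $|I_\lambda| = O(\lambda^2 |y|^{-3})$ for $|y| \geq \lambda,$ we have
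\begin{equation}\label{gluelimit}
\cE(A \#_\lambda I) \longrightarrow \cE(A) + \cE(I) \qquad (\lambda \to 0),
\end{equation}
uniformly over compact families of data. The same limit holds for any smooth gauge with $A(x) = 0.$ It also holds for any cutoff radii $s_1 \geq \lambda$ (for $A$) and $s_2$ (for $I_\lambda$) with $s_1 \to 0$ and $\lambda / s_2 \to 0,$ and along linear interpolations between such cutoffs.

Gluing changes the bundle. By a family of connections over a compact space $K$ we shall therefore mean a bundle over $K \times M$ with a connection in the $M$ directions, smooth along $M$ and continuous in $K.$ A family over a disk can be trivialized to give a map into $\cA.$ Likewise, a homotopy of families that starts from a map into $\cA$ gives a homotopy of maps into $\cA.$

\section{Extraction of a bubble}\label{extractsection}

\begin{defn}
Let $d$ be the distance from a point of $M,$ and let $0 \leq R' < R$ be small. A \emph{site} is a set $S$ of the following form, and $\hat{S}$ is its \emph{enlargement}:
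$$S = \{ 2R'/3 \leq d \leq 3R/2 \}, \qquad \hat{S} = \{ R'/2 \leq d < 2R \}.$$
A path of connections is \emph{supported in} $S$ if it is constant outside a compact subset of the interior of $S.$
\end{defn}

\begin{thm}\label{extractthm}
Suppose $\cE(A) \leq E_0.$ There are at least $ck/N$ sites $S,$ with disjoint enlargements, such that
\begin{equation}\label{sitebounds}
cN \leq m_A(\hat{S}) \leq CN, \qquad m_A^+(\hat{S}) + R^4 \leq CN/k,
\end{equation}
each of which has the following property. There is a path starting at $A$ and supported in $S,$ along which
\begin{equation}\label{cost}
\cE \leq \cE(A) + C N^7 / k,
\end{equation}
and whose last part is $A^- \#_\lambda I$ with $\lambda \searrow 0.$ Here $A^-$ is a smooth connection on a bundle over $M,$ and $I$ is a connection on $S^4$ of positive charge, with energy at most $CN$ and $\cE(I) \leq C N^7/k.$
\end{thm}

This is a local, Riemannian counterpart of the degeneration of stable bundles of large charge to singular sheaves, used by Gieseker and Li \cite{gl} and O'Grady \cite{ogrady}. The proof occupies the rest of the section.

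\subsection{Choice of annuli}
We use a theorem of Grigor'yan, Netrusov, and Yau \cite[Theorem 1.1]{gny}. For any finite nonatomic measure $m$ on $M$ and any $n \geq 1,$ there are $n$ annuli $\{R' \leq d < R\},$ each of measure at least $c \, m(M)/n,$ whose doubles $\{R'/2 \leq d < 2R\}$ are disjoint. The constant $c$ depends only on $M.$

Apply this with $m = m_A$ and $n = \lceil k/N \rceil.$ For at least half of the doubles, each of $m_A,$ $m_A^+,$ and the volume is at most $6/n$ times its total value. These define the sites in (\ref{sitebounds}). Fix one of them, and write $U_0 = \{ R' \leq d < R \},$ so that $m_A(U_0) \geq cN.$

\begin{lemma}\label{annuluslemma}
There are an open annulus $U,$ of length $T,$ and numbers $\Lambda \geq 1$ and $\nu \geq \epsilon_1$ as follows. The annulus obtained by lengthening $U$ by one at each end lies in $S,$ and
\begin{equation}\label{annulusbounds}
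\Lambda \log k \leq T \leq N, \qquad \nu \Lambda^3 \geq c N^{1/2}, \qquad m_A \{ \ell \geq \Lambda \} \geq \nu, \qquad m_A(U) \leq C \nu.
\end{equation}
Here $\ell : U \to (0, T/2]$ is the logarithmic distance to $\partial U.$
\end{lemma}
\begin{proof}
Suppose first that some ball $B_s(x)$ with $B_{100s}(x) \subset S$ has energy at least $N^{1/2}.$ If $m_A(B_{10s}(x)) > C \, m_A(B_s(x))$ for a suitable $C,$ then some ball of radius $s/2$ centered in $B_{10s}(x)$ has at least as much energy as $B_s(x),$ and we pass to that ball. Since $A$ is smooth, this process stops. We may thus assume $m_A(B_{10s}(x)) \leq C \, m_A(B_s(x)).$

Choose $x' \in B_s(x)$ so that $B_{20s/k}(x')$ contains at most half of the energy of $B_s(x).$ Take $U$ centered at $x',$ with radii $6s/k$ and $6s,$ and put $\Lambda = 1$ and $\nu = \frac12 m_A(B_s(x)).$

If there is no such ball, then $R' > 0,$ and each unit shell in $U_0$ has energy at most $C N^{1/2}.$ After a length $N^{1/3}$ is removed from each end of $U_0,$ energy at least $cN$ remains. By Lemma \ref{necklemma}$a,$ the remaining part contains a unit shell of energy at least $\epsilon_1.$ Put $\Lambda = N^{1/4},$ and consider the annuli of length $2j\Lambda$ centered on this shell, for $\log k \leq j \leq 2 \log k.$ Their energies lie between $\epsilon_1$ and $CN,$ so two consecutive energies have ratio at most two. Let $U$ be the larger of these two annuli, and $\nu$ the energy of the smaller.
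\end{proof}

\subsection{The inverted metric}
Take normal coordinates $x$ at the center of $U,$ rescaled so that $U = \{ e^{-T/2} < |x| < e^{T/2} \}.$ Choose $p$ with $|p| = 1,$ and put
$$\Omega = U \setminus \{ |x - p| \leq e^{-2N^3} \}, \qquad y = \frac{x - p}{|x - p|^2}, \qquad \tilde{g} = |x - p|^{-4} g.$$
Orient the $y$-space so that $y$ preserves orientation. Note that $|y| = 1/|x - p|$ and $|y + p| = |x| / |x - p|.$ Let $r = \min ( |y|, |y + p| ).$ Since $|x|^j |\partial_x^j (g - g_{\R^4})| \leq C R^2,$ we have
\begin{equation}\label{metricbound}
r^j | \partial_y^j ( \tilde{g} - g_{\R^4} ) | \leq C R^2 \leq C \sqrt{N/k} \qquad (j = 0, 1, 2).
\end{equation}
Extend $\tilde{g}$ to the whole $y$-space, preserving (\ref{metricbound}), so that it is Euclidean near $0,$ $-p,$ and $\infty.$ In the rest of this section, $\cD,$ $\Delta,$ and norms of 1-forms are taken with respect to $\tilde{g}.$ Orthonormalizing the coordinate frame gives structures $J_\alpha$ with $|\nabla J_\alpha| \leq \delta / r,$ where $\delta = C \sqrt{N/k}.$

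Let $s_1 = T/2 + \log |y|$ and $s_2 = T/2 + \log |y + p|,$ and define
$$\varepsilon = N^{-4}, \qquad \kappa = N^6 / k, \qquad \chi = 1 + \sum_{i = 1}^2 \left( \varepsilon s_i - e^{- s_i / \Lambda} \right).$$
Where $\ell \leq T/4,$ one of the $s_i$ equals $\ell + o(1)$ and the other equals $T/2 + o(1).$ Elsewhere on $\Omega,$ both are at least $T/4 - 1.$ Also $s_i \leq C N^3$ on $\Omega.$ It follows that
\begin{equation}\label{chishape}
\chi = 1 - e^{- \ell / \Lambda} + o(1) \quad \text{on } \Omega.
\end{equation}
The Euclidean Laplacian of $\psi(\log |y|)$ is $(\psi'' + 2 \psi') / |y|^2.$ Since $\Lambda \geq 1$ and $\delta = o(\varepsilon),$ we obtain
\begin{equation}\label{chisubharmonic}
|d\chi| \leq C / r, \qquad \Delta \chi \geq \varepsilon / r^2 \quad \text{on } \Omega.
\end{equation}

\begin{prop}\label{zeromodeprop}
Fix $c_1 > 0,$ and let
$$\Omega_0 = \{ \ell \geq c_1 \Lambda, \,\, |x - p| \geq e^{-3N^3/2} \} \subset \Omega.$$
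Suppose that $A'$ is a connection on $\Omega$ with
$$m_{A'}(\Omega) \leq C \nu, \qquad m^+_{A'}(\Omega) = o(1), \qquad m_{A'}(\Omega_0) \geq \nu / 8.$$
Then there is a 1-form $b \neq 0,$ compactly supported in $\Omega,$ with $\| \cD_{A'} b \|_2 \leq k^{-1} \| b / r \|_2.$
\end{prop}
\begin{proof}
Put $H = (\nu \Lambda^3)^{1/4} \geq c k^{\gamma / 80},$ and fix an integer $n > 1 + 200/\gamma.$ Let $w > 0$ be a small constant, to be chosen.

Each of the three components of $\Omega \setminus \Omega_0$ is an annulus of length at least $c_1 \Lambda.$ It therefore contains an annulus of length $2 w \Lambda$ and energy at most $C w \nu.$ Let $L$ be the union of the three halves of these annuli that are nearer to $\Omega_0.$ In each of the other three halves, choose a slice with $e \leq C \nu / \Lambda.$ Replace everything beyond the slice by a cap, whose energy is at most
$$C (\nu / \Lambda)^{3/4} = C \nu / H = o(\nu).$$
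The result is a connection on the $y$-space that is flat near infinity. Its charge is at least $\nu/8 - o(\nu).$ If $L'$ denotes the union of $L$ and all that lies beyond it, then the energy in $L'$ is at most $C w \nu.$

Let $\dot{H}^1$ be the completion of $C_c^\infty$ in the norm $\| \nabla b \|_2.$ For the trivial connection and the flat metric, $\cD : \dot{H}^1 \to L^2$ is an isomorphism. By excision and the index theorem \cite[\S 7.1]{donkron}, our operator $\cD : \dot{H}^1 \to L^2$ is Fredholm, and its index is a fixed positive multiple of the charge. Hence
\begin{equation}\label{kernelbound}
\dim \ker \cD \geq c \nu.
\end{equation}

By (\ref{metricbound}) and Hardy's inequality, the term involving $Rm$ in (\ref{weitz1}) can be absorbed into $\| \nabla b \|_2^2.$ Apply Lemma \ref{clrlemma} to a constant multiple of the potential
$$V = |F| \, 1_{L'} + \frac{H^2}{\Lambda^2 r^2} \, 1_L, \qquad \int V^2 \leq C w \nu + C w H^4 \Lambda^{-3} \leq C w \nu.$$
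We obtain a subspace $Y \subset \dot{H}^1,$ of codimension at most $C w \nu,$ such that
\begin{equation}\label{Yestimate}
\| \nabla b \|_2 + \frac{H}{\Lambda} \| 1_L b / r \|_2 \leq C \| \cD b \|_2 \qquad (b \in Y, \,\, \mathrm{supp} \, b \subset L').
\end{equation}

Choose cutoffs $\beta_1, \ldots, \beta_n,$ supported in $L'$ and equal to one on $L' \setminus L,$ such that $\beta_{j+1} = 1$ on the support of $\beta_j$ and $|d \beta_j| \leq Cn / (w \Lambda r).$ Put $\beta_{n+1} = 1.$ Now fix $w$ so small that $n \cdot C w \nu$ is less than the bound in (\ref{kernelbound}). Then there is a nonzero $b_0 \in \ker \cD$ with $\beta_j b_0 \in Y$ for $j = 1, \ldots, n.$

Let $h_j = \| 1_L \beta_j b_0 / r \|_2.$ By (\ref{Yestimate}),
$$\frac{H}{\Lambda} h_j \leq C \| \, |d\beta_j| \, b_0 \|_2 \leq \frac{C}{\Lambda} h_{j+1}.$$
Therefore $h_1 \leq h_2 \leq (C/H)^{n-1} h_{n+1} \leq k^{-2} h_{n+1}.$ The form $b = (1 - \beta_1) b_0$ is compactly supported in the part of $\Omega$ where $A'$ was not changed, and
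$$\| \cD b \|_2 \leq C k^{-2} h_{n+1}, \qquad \| b / r \|_2 \geq h_{n+1} - h_1 \geq \tfrac12 h_{n+1}.$$
This proves the Proposition if $h_{n+1} > 0.$ If $h_{n+1} = 0,$ then (\ref{Yestimate}) gives $\beta_1 b_0 = 0,$ so $b = b_0$ is a nonzero element of $\ker \cD.$
\end{proof}

\subsection{Proof of Theorem \ref{extractthm}}
Define $\Phi$ and $f$ by (\ref{Phidef}). Let $\cC$ be the set of connections that can be reached from $A$ by a polygonal path, compactly supported in $\Omega,$ along which $\Phi \leq \Phi(A).$

For $A' \in \cC,$ the charge in $\Omega$ is the same as for $A,$ so $m_{A'}(\Omega) - m_A(\Omega) = 2 ( \cE(A') - \cE(A) ).$ Since $|\chi| \leq 2,$ the inequality $\Phi(A') \leq \Phi(A)$ gives
\begin{equation}\label{Cbounds}
m^+_{A'}(\Omega) \leq C \kappa N = C N^7 / k, \qquad m_{A'}(\Omega) \leq C \nu.
\end{equation}
Thus (\ref{cost}) holds on $\cC,$ and $\Phi$ is bounded below there. The same inequality also gives
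\begin{equation}\label{fmonotone}
f(A') \geq f(A) - m_A^+(\Omega) / \kappa = f(A) - o(1).
\end{equation}

We claim that for some $A' \in \cC$ and some $z \in \bar{U},$
\begin{equation}\label{concentration}
m_{A'} \left( B_{e^{-N^3} |z|} (z) \right) \geq \epsilon_1 / 10.
\end{equation}
Suppose not. Taking $z = p,$ we see that the set $\{ |x - p| < e^{-3N^3/2} \}$ has energy less than $\nu/10$ for every $A' \in \cC.$ By (\ref{annulusbounds}) and (\ref{chishape}),
$$f(A) \geq \tfrac{9}{10} (1 - e^{-1}) \nu - o(\nu).$$
Hence, by (\ref{fmonotone}), $\int_\Omega (1 - e^{-\ell / \Lambda}) |F_{A'}|^2 \geq \nu / 2$ throughout $\cC.$ For small $c_1,$ the region $\{ \ell < c_1 \Lambda \}$ contributes at most $\nu/4$ to this integral. Therefore $m_{A'}(\Omega_0) \geq \nu / 8,$ and Proposition \ref{zeromodeprop} applies to every $A' \in \cC.$

Normalize the resulting form by $\| b / r \|_2 = 1.$ Note that $\kappa \varepsilon = N^2/k,$ whereas $\delta^2 = CN/k.$ By Lemma \ref{hessianlemma} and (\ref{chisubharmonic}), in one of the directions $b' = \pm J_\alpha b,$ the polynomial $\Phi(A' + tb')$ has nonpositive linear coefficient and quadratic coefficient at most $- \kappa \varepsilon / 8.$

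Because (\ref{concentration}) fails, all connections in $\cC$ have small energy on the balls of one fixed finite cover of $\bar{\Omega}.$ If $\epsilon_1$ is small enough, (\ref{weitz1}) and the Sobolev inequality bound $\| \nabla b' \|_2 + \| b' \|_4$ independently of $A' \in \cC.$ (The bound may depend on $A$ and $k.$) By (\ref{fexpansion}), the cubic and quartic coefficients are then bounded independently of $A'.$ So from every point of $\cC,$ the function $\Phi$ can be lowered by a fixed amount without leaving $\cC.$ This contradicts the lower bound on $\Phi,$ and proves the claim.

Take $A'$ and $z$ as in (\ref{concentration}). The annulus about $z$ with radii $e^{-N^3}|z|$ and $|z|/10$ lies in $S,$ so its energy is at most $CN.$ It therefore contains an annulus of length $N$ with energy at most $\epsilon_1.$ By Lemma \ref{necklemma}$b,$ we may deform $A'$ to be flat on a shell around $z,$ while preserving (\ref{cost}).

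Let $I$ be the connection inside this shell, written in normal coordinates at $z$ and extended flatly to $S^4.$ Let $A^-$ be the connection outside, extended flatly over the ball. The energy of $I$ lies between $\epsilon_1 / 20$ and $CN,$ and
$$\cE(I) \leq C N^7 / k + C R^4 N \leq C N^7 / k.$$
In particular, $I$ has positive charge. Contracting $I$ toward $z$ by dilations preserves (\ref{cost}), and gives $A^- \#_\lambda I$ for small $\lambda.$ \qed

\section{Insertion estimates}\label{insertsection}

Taubes \cite{taubesconn} observed that gluing a suitably oriented instanton at a point where $F^+ \neq 0$ lowers $\cE.$ In our situation $F^-$ may be large everywhere, and a simple cutoff would gain only about $1/k.$ We improve this by a linear correction, estimated in a norm borrowed from \cite{taubesstable}.

\begin{prop}\label{insertprop}
Suppose that $\cE(A) \leq E_0$ and that (\ref{goodball}) holds. There are at least $c \, \theta^{-2}$ sites $S,$ with disjoint enlargements, such that
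\begin{equation}\label{gainsitebounds}
c \, \theta^2 \leq m_A^+(\hat{S}) \leq C \theta^2, \qquad m_A(\hat{S}) \leq C k^\gamma,
\end{equation}
each of which has the following property. Let $I$ be as in Theorem \ref{extractthm}. There is a path supported in $S,$ along which $\cE \leq \cE(A) + o(\theta^2),$ and at whose end
$$\cE \leq \cE(A) - c_0 \theta^2.$$
Here $0 < c_0 < 1/2$ is a constant. The path starts either at $A,$ or at $A \#_\lambda I$ for a certain gluing point $x \in S$ and any sufficiently small $\lambda.$ In the second case, the path remains bounded in $C^\infty_{loc}(M \setminus \{x\})$ as $\lambda \to 0.$
\end{prop}
\begin{proof}
Let $s = \mu \sqrt{\theta},$ and cover $B_\mu$ by balls of radius $s/4$ with bounded overlap. By (\ref{goodball}), each has $m_A^+ \leq C \theta^2,$ so at least $c \, \theta^{-2}$ of them have $m_A^+ \geq c \, \theta^2.$ Pass to a fixed fraction of these for which the concentric balls of radius $2s$ are disjoint. Half of the latter have energy at most $C k \theta^2 = C k^\gamma.$ The corresponding closed balls of radius $s$ are our sites.

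Fix one site and rescale it to the unit ball $B_1.$ Then
\begin{equation}\label{rescaledsite}
|Rm| + |F_A^+| \leq C \theta, \qquad m_A^+(B_{1/4}) \geq c \, \theta^2, \qquad m_A(B_1) \leq C k^\gamma.
\end{equation}

\vspace{2mm}

\noindent \emph{Step 1: the linear correction.} Let $A'$ be any connection on $B_1$ of energy at most $C k^\gamma.$ For a self-dual form $e$ supported in $B_{1/3},$ put
$$[e] = \| e \|_2 + \sup_{x} \int \frac{|e(y)|}{d(x,y)^2} \, dV_y.$$
Solve $\nabla^* \nabla u = e$ with $u = 0$ on $\partial B_1.$ Let $\beta$ be a cutoff for $B_{1/2} \subset B_{3/4},$ and define
$$b = - 2 D^*_{A'} (\beta u), \qquad \cR_{A'} e = e - \nabla^* \nabla (\beta u) = 2 \nabla_{\nabla \beta} u + (\Delta \beta) u.$$
By Kato's inequality, $|u(x)| \leq C \int |e(y)| \, d(x,y)^{-2} \, dV_y.$ Together with Caccioppoli's inequality, this gives
\begin{equation}\label{Rbound}
\| u \|_\infty \leq C [e], \qquad \| \cR_{A'} e \|_2 \leq C \| e \|_1.
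\end{equation}
For $v = \beta u,$ integration by parts yields
\begin{align*}
\| \nabla v \|_4^2 & \leq C \| v \|_\infty \| \nabla^2 v \|_2 \\
\| \nabla^2 v \|_2^2 & \leq \| \nabla^* \nabla v \|_2^2 + C k^{\gamma/2} \left( \| \nabla v \|_4^2 + \| v \|_\infty \| \nabla^2 v \|_2 \right).
\end{align*}
Hence $\| b \|_4^2 \leq C k^{\gamma/2} [e]^2.$ If $[e] + \| F^+_{A'} \|_{L^2(B_1)} \leq C \theta^{5/8},$ then (\ref{weitz2}) implies
\begin{equation}\label{correction}
\| F^+_{A' + b} - F^+_{A'} + e - \cR_{A'} e \|_2 \leq C k^{\gamma/2} \theta^{5/4} = o(\theta).
\end{equation}

\vspace{2mm}

\noindent \emph{Step 2: the harmonic part of $F^+.$} Define $\phi$ on $B_{1/3}$ by
$$\int \LA \phi, e \RA = \int \LA F_A^+, \cR_A e \RA.$$
By (\ref{Rbound}), $|\phi| \leq C \theta.$ Since $\cR_A \nabla^* \nabla v = 0$ for $v \in C_c^\infty(B_{1/3}),$ we have $\nabla^* \nabla \phi = 0.$

Let $e = \beta' F_A^+,$ where $\beta'$ is a cutoff for $B_{1/4} \subset B_{3/10}.$ Then $\int \LA F_A^+, e \RA \geq c \, \theta^2.$ Suppose that $\int \LA \phi, e \RA \leq \frac12 \int \LA F_A^+, e \RA.$ Applying (\ref{correction}) to $te,$ we get
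$$\cE(A + tb) \leq \cE(A) - c t \theta^2 + C t^2 \theta^2 + o(\theta^2) \qquad (0 \leq t \leq 1).$$
This gives the required path, starting at $A.$

We may therefore assume the opposite inequality. Then $|\phi| \geq c \, \theta$ on a subset of $B_{3/10}$ of volume at least $c.$ Put
$$\rho_0 = \theta^{1/200}, \qquad \rho = \theta^{1/20}.$$
By averaging, this subset contains a point $x$ with $m_A(B_{\rho_0}(x)) \leq C k^\gamma \rho_0^4 = o(1).$ Choose Uhlenbeck's Coulomb gauge \cite{uhlenbeck} on $B_{\rho_0}(x).$ Since $F_A^+$ is bounded, interior estimates for $d^* \oplus d^+$ bound the connection form in $W^{1,8} \subset C^{1/2}$ at scale $\rho_0.$ After a further smooth gauge transformation, the form vanishes at $x.$ In normal coordinates $y$ at $x,$ we then have $|A| \leq C \rho_0^{-3/2} |y|^{1/2}.$ Interior estimates for $\phi$ give $|\phi - \phi(x)| \leq C \theta |y| / \rho_0.$ In particular,
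\begin{equation}\label{localgauge}
|A| \leq |y|^{1/4}, \qquad \phi = \phi(x) + o(\theta) \qquad (|y| \leq 2 \rho).
\end{equation}

\vspace{2mm}

\noindent \emph{Step 3: normalizing the bubble.} Note that $\cE(I) \leq C N^7/k = o(\theta^2).$ By Proposition \ref{retractprop} on the round $S^4,$ we may deform $I$ to a nontrivial instanton without increasing $\cE.$ We may then move it by conformal transformations and rotate its frame. By (\ref{gluelimit}), all of these deformations can be performed on $A \#_\lambda I$ when $\lambda$ is small.

The pullback of $I$ by $y \mapsto y / |y|^2$ is self-dual. Translate and dilate it so that its curvature attains the maximum norm, equal to one, at the origin. All covariant derivatives of the curvature are then universally bounded. Using radial gauge at the origin and inverting back, we obtain
\begin{equation}\label{dipole}
I = I^0 + O(|y|^{-4}), \qquad I^0 = \frac{\iota_y \omega}{2 |y|^4}, \qquad |\partial I| = O(|y|^{-4}) \qquad (|y| \geq 1),
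\end{equation}
with universal constants, where $\omega \in \Lambda^+ \otimes \gothg$ and $|\omega| = 1.$

The representation $\Lambda^+ \otimes \gothg$ of $SO(4) \times G$ is irreducible and nontrivial. A nonzero linear function on it therefore has mean zero over the orbit of $\omega,$ without vanishing there identically. By compactness, we can rotate $I$ so that
\begin{equation}\label{orientation}
\LA \phi(x), \omega \RA \geq c \, \theta.
\end{equation}

\vspace{2mm}

\noindent \emph{Step 4: expanding the bubble.} For $0 < \lambda^2 \leq \theta,$ use the gauges (\ref{localgauge}) and (\ref{dipole}) to define
$$A_\lambda = (1 - \zeta_{2\lambda}) A + \zeta_\rho I_\lambda, \qquad e_\lambda = (1 - \zeta_\lambda) \left( F^+_{A_\lambda} - F_A^+ \right).$$
The metric differs from the Euclidean one by $O(\theta |y|^2).$ Since $A_\lambda = I_\lambda$ on $B_{2\lambda}(x),$ it follows that $\| \zeta_\lambda F^+_{A_\lambda} \|_2 \leq C \theta \lambda^2 k^{\gamma/2} = o(\theta).$ By (\ref{localgauge}) and (\ref{dipole}),
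\begin{equation}\label{elambda}
e_\lambda = (d \zeta_\rho \wedge I^0_\lambda)^+ + O \left( \lambda^2 |y|^{-11/4} \right),
\end{equation}
with support in $\{ \lambda \leq |y| \leq 2 \rho \}.$ Consequently
$$\| e_\lambda \|_1 \leq C \lambda^2, \qquad [e_\lambda] \leq C \left( \lambda^2 \rho^{-2} + \lambda^{5/4} \right) \leq C \theta^{5/8}.$$
Let $u_\lambda$ and $b_\lambda$ be given by Step 1, applied to $A_\lambda$ and $e_\lambda.$ By (\ref{correction}),
$$\| F^+_{A_\lambda + b_\lambda} - (1 - \zeta_\lambda) F_A^+ - \cR_{A_\lambda} e_\lambda \|_2 = o(\theta).$$
In view of (\ref{Rbound}), this gives
\begin{equation}\label{energyexpansion}
\cE(A_\lambda + b_\lambda) \leq \cE(A) + 2 \int \LA F_A^+, \cR_{A_\lambda} e_\lambda \RA + C \lambda^4 + o(\theta^2).
\end{equation}

To evaluate the integral, regard $(1 - \zeta_{4\lambda}) u_\lambda$ as a section of the original bundle, and let $e' = \nabla_A^* \nabla_A ( (1 - \zeta_{4\lambda}) u_\lambda ).$ Then $e'$ is supported in $B_{2\rho}(x),$ and $\cR_A e' = \cR_{A_\lambda} e_\lambda.$ The integral in (\ref{energyexpansion}) is therefore $\int \LA \phi, e' \RA.$ We have
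$$|e' - e_\lambda| \leq |e_\lambda| \, 1_{\{ |y| \leq 8 \lambda \}} + C \lambda^2 \left( |y|^{-4} |u_\lambda| + |y|^{-3} |\nabla u_\lambda| \right) 1_{\{ |y| \geq 4 \lambda \}},$$
as well as $\| u_\lambda \|_\infty \leq C \theta^{5/8}$ and $\| \nabla u_\lambda \|_2^2 = \int \LA e_\lambda, u_\lambda \RA \leq C \lambda^2 \theta^{5/8}.$ Hence $\| e' - e_\lambda \|_1 = o(\theta).$ The error term in (\ref{elambda}) also has $L^1$ norm $o(\theta).$ By (\ref{localgauge}), we conclude that
$$\int \LA \phi, e' \RA = \int d\zeta_\rho \wedge \LA I^0_\lambda \wedge \phi(x) \RA + o(\theta^2) = - \frac{\pi^2}{2} \lambda^2 \LA \phi(x), \omega \RA + o(\theta^2).$$

With (\ref{orientation}), the estimate (\ref{energyexpansion}) becomes
$$\cE(A_\lambda + b_\lambda) \leq \cE(A) - c \, \theta \lambda^2 + C \lambda^4 + o(\theta^2).$$
We let $\lambda^2$ increase to a small constant multiple of $\theta.$

It remains to join this path to $A \#_\lambda I.$ As $\lambda \to 0$ we have $[e_\lambda] \to 0,$ so $\| b_\lambda \|_4 + \| \nabla b_\lambda \|_2 \to 0,$ and $b_\lambda \to 0$ smoothly away from $x.$ By \S \ref{gluesection}, the connections $A \#_\lambda I$ and $A_\lambda + b_\lambda$ can therefore be joined at a cost that tends to zero with $\lambda.$
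\end{proof}

\section{Proof of Main Theorem}

\begin{lemma}\label{disjointlemma}
Let $S$ be a site, and let $\{S_j\}$ be sites with disjoint enlargements. At most $C$ of the $S_j$ meet $S$ without satisfying $\hat{S}_j \subset \hat{S}.$
\end{lemma}
\begin{proof}
Each such $\hat{S}_j$ is connected, so it crosses one of the two shells that make up $\hat{S} \setminus S.$ Its outer radius is then at least a fixed multiple of the radius of that shell. It is also at least four times the inner radius of $\hat{S}_j.$ Hence $\hat{S}_j$ occupies a fixed fraction of the volume of the shell.
\end{proof}

\begin{prop}\label{minmaxprop}
For $k \geq k_1(M,G,q,a,\gamma,E_0)$ and $0 \leq n \leq q + 1,$ the following holds. If a map $\partial D^n \to \cA^a$ extends to a map $D^n \to \{ \cE < E_0 \},$ then it extends to a map $D^n \to \{ \cE < a + \theta^2 \}.$
\end{prop}
\begin{proof}
Let $E_*$ be the infimum of $\max \cE$ over all extensions, and suppose for contradiction that $E_* \geq a + \theta^2.$ Write $\eta = c_0 \theta^2,$ and choose an extension with $\max \cE < \min (E_0, E_* + \eta / 4).$ Apply (YM) for unit time, and call the resulting family $A_z,$ where $z \in D^n = [0,1]^n.$ Put
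$$Z = \{ z : \cE(A_z) \geq E_* - \eta \}.$$
This is a compact set disjoint from $\partial D^n.$ We will deform the family, relative to $\partial D^n,$ so that $\max \cE < E_*.$ On attaching the flow lines of the boundary values as a collar, this contradicts the definition of $E_*.$

\vspace{2mm}

\noindent \emph{Step 1: choice of sites.} For $w \in Z,$ Proposition \ref{ballprop} shows that $A_w$ satisfies (\ref{goodball}). Theorem \ref{extractthm} and Proposition \ref{insertprop} therefore provide two lists of sites for $A_w,$ each with at least $c k^{1 - \gamma}$ members. Choose a neighborhood $W_w$ of $w,$ disjoint from $\partial D^n,$ with two properties. First, for $z \in W_w,$ the bounds (\ref{sitebounds}) and (\ref{gainsitebounds}) hold for $A_z$ up to a factor of two. Second, on any of these sites, linearly deforming $A_z$ to $A_w$ near the support of the corresponding path changes $\cE$ by at most $1/k.$

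Subdivide $D^n$ into equal cubes. We take them so small that each cube $K$ meeting $Z$ lies in some $W_w,$ with $w = w(K),$ together with all adjacent cubes. Consider these cubes in turn. To each $K$ we assign one site from each list for $A_{w(K)},$ in such a way that the two sites are disjoint from each other and from the sites already assigned to adjacent cubes.

This is possible for the following reason. Adjacent cubes have a point $z$ in common, and the bounds for both cubes apply to $A_z.$ By these bounds and Lemma \ref{disjointlemma}, any site already chosen meets at most $C k^\gamma$ members of either list. There are at most $2 \cdot 3^n$ sites to be avoided.

\vspace{2mm}

\noindent \emph{Step 2: the move attached to a cube.} For $z \in W_{w(K)},$ define a path starting at $A_z,$ with time parameter $t \in [0,4],$ in four stages:
\begin{enumerate}
\item Deform $A_z$ to $A_{w(K)}$ on the two sites.
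\item Follow the path of Theorem \ref{extractthm} in the first site, ending with a bubble $I_K$ of scale $\lambda$ at a point $p_K.$
\item Remove the bubble from $p_K,$ and glue it in at scale $\lambda$ at successive points of an arc $\Gamma_K$ leading to the point $x_K$ of Proposition \ref{insertprop}.
\item Follow the path of Proposition \ref{insertprop} in the second site.
\end{enumerate}
If the last path does not require a bubble, stages (2) and (3) are taken to be constant. Since $M$ is connected and four-dimensional, we may choose the arcs belonging to adjacent cubes to be disjoint.

Away from the endpoints of the arcs, the bundles occurring in stages (1), (2), and (4) can be continuously identified with $P.$ For the gluing in stage (3), we use a fixed path of frames along $\Gamma_K$ with the required values at the two ends. Such a path exists because $SO(4) \times G$ is connected.

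\vspace{2mm}

\noindent \emph{Step 3: simultaneous moves.} Choose continuous functions $t_K : D^n \to [0,4],$ equal to $4$ on $K$ and supported in a small neighborhood of $K.$ For each $z,$ the cubes with $t_K(z) > 0$ are pairwise adjacent, so there are at most $2^n$ of them, and their sites are disjoint.

Define $A'_z$ by running each move up to time $t_K(z).$ More precisely, first make all of the modifications within the sites, omitting the bubbles for which $2 < t_K(z) < 3.$ Then glue in the omitted bubbles at their current positions. The family $A'_z$ is continuous. Scaling all the $t_K$ to zero gives a homotopy to $A_z,$ relative to $\partial D^n.$

The modifications within the sites have disjoint supports, so their effects on $\cE$ add. A traveling bubble may cross the sites of other cubes, but it avoids the endpoints of their arcs. Near $\Gamma_K,$ the connection to which it is glued therefore ranges over a compact set independent of $\lambda.$ By (\ref{gluelimit}), if $\lambda$ is small enough, each traveling bubble adds at most $\cE(I_K) + 1/k$ to $\cE.$

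Since $N^7/k = o(\theta^2),$ it follows that
$$\cE(A'_z) \leq \cE(A_z) + o(\theta^2) \quad (z \in D^n), \qquad \cE(A'_z) \leq \cE(A_z) - \eta + o(\theta^2) \quad (z \in Z).$$
The second inequality holds because at least one move is completed at each point of $Z.$ Hence $\max \cE(A'_z) \leq E_* - \eta/2,$ as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $0 \leq n \leq q + 1,$ and let $\alpha_0 : \partial D^n \to \cA^a$ be given. The case $n = 0,$ in which the boundary is empty, will show that $\cA^a$ is nonempty when applied with $a/2$ in place of $a.$ Extend $\alpha_0$ to a family $\mathbf{A}_0 : D^n \to \cA.$

Let $I$ be an instanton of charge one on $S^4,$ and let $\bar{I}$ be its reflection. Define
$$\mathbf{A}_{j+1} = \mathbf{A}_j \#_{\lambda_j} I,$$
a family of charge $k + j + 1,$ and let $\alpha_j$ be the restriction of $\mathbf{A}_j$ to $\partial D^n.$ By (\ref{gluelimit}), we can choose the $\lambda_j$ so that $\cE(\mathbf{A}_j) \leq \cE(\mathbf{A}_0) + 1$ for all $j.$ We say that $\alpha_j$ \emph{bounds below} $b$ if it extends to a map from $D^n$ into $\{ \cE < b \}.$

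We claim that there is a constant $C_G,$ depending only on $G,$ such that
\begin{equation}\label{descent}
\alpha_{j+1} \text{ bounds below } a + 2 \quad \Longrightarrow \quad \alpha_j \text{ bounds below } a + C_G.
\end{equation}
Under this hypothesis, since the space of connections is affine, $\mathbf{A}_{j+1}$ is homotopic relative to $\partial D^n$ to a family with $\cE < a + 2.$ Glue a very small copy of $\bar{I}$ into the whole homotopy. Place it at a point of the flat shell surrounding the last copy of $I,$ using the frame in which that copy was glued. This raises $\cE$ by at most two.

The initial family of the new homotopy is $\mathbf{A}_j,$ flattened on a small ball, with truncated copies of $I$ and $\bar{I}$ inserted side by side. By adjusting cutoffs, positions, and scales, we can deform this pair to one fixed configuration on $\R^4$ that is trivial outside a ball. This configuration has charge zero, so a fixed compactly supported path joins it to the trivial connection. Finally, we undo the flattening. All of these steps keep $\cE - \cE(\mathbf{A}_j)$ below a constant depending only on $G.$

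We have thus constructed a homotopy from $\mathbf{A}_j$ to a family with $\cE < a + 4,$ whose boundary values stay below $a + C_G.$ The boundary values together with the final family form the disk required in (\ref{descent}).

Now take $E_0 = a + C_G,$ and let $k_0$ be so large that Proposition \ref{minmaxprop} applies at both levels $a$ and $a + 1.$ Note that $k_0$ does not depend on $\alpha_0.$

For $j$ sufficiently large, Proposition \ref{minmaxprop} also applies with the energy bound $\max \cE(\mathbf{A}_0) + 2$ in place of $E_0.$ It shows that $\alpha_j$ bounds below $a + 2.$ By (\ref{descent}), $\alpha_{j-1}$ bounds below $E_0,$ and so by Proposition \ref{minmaxprop} it bounds below $a + 2.$ Descending in this way, we find that $\alpha_0$ bounds below $E_0.$ A final application of Proposition \ref{minmaxprop} shows that it bounds below $a + \theta^2 = a + k^{\gamma - 1}.$
\end{proof}

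\begin{proof}[Proof of Corollary \ref{maincor}]
Choose $a = a_0 < a_1 < \cdots < a_{q+2} = b.$ Suppose that the $(n-1)$-skeleton of $K$ has been moved into $\cB^{a_n}.$ Since $\cA \to \cB$ is a principal bundle, each $n$-cell lifts to $\cA,$ with boundary in $\cA^{a_n}.$ By Theorem \ref{mainthm} and the convexity of $\cA,$ the cell can be moved into $\cB^{a_{n+1}}$ relative to its boundary. This proves the first assertion by induction.

It follows that a class in $H_i(\cB^a)$ which vanishes in $\cB$ already vanishes in $\cB^b.$ The first assertion, applied to the levels $a/2 < a,$ also shows that $H_i(\cB^a) \to H_i(\cB)$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ajthm}]
By conformal invariance, we may assume that the metric itself satisfies (\ref{halfpic}). Apply Theorem \ref{mainthm} with $a = \epsilon_*/2.$ For large $k,$ the set $\cA^{\epsilon_*}$ is nonempty, and every map $S^i \to \cA^0$ with $i \leq q$ extends to a disk in $\cA^{\epsilon_*}.$ By Proposition \ref{retractprop}, the flow carries this disk into $\cA^0$ while fixing its boundary. Thus $\cA^0$ is $q$-connected. Since $\cA^0$ is the homotopy fiber of $\cB^0 \to \cB,$ the remaining assertions follow.
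\end{proof}

\appendix

\section{Global gauges and eigenvalue counting}

\subsection{Gauges on the three-sphere}
In Proposition \ref{zeromodeprop}, the energy of a cap has to be much smaller than that of its slice. This requires a global gauge with a linear bound. The following estimate is in the spirit of Petrache and Rivi\`ere \cite{pr}.

\begin{lemma}\label{gaugelemma}
Let $B$ be a smooth $G$-connection on $S^3,$ and let $e = \int |F_B|^2.$ There is a global gauge in which $\int |B|^4 \leq C \min (e, e^2).$
\end{lemma}
\begin{proof}
For $e$ below a small constant $\epsilon_2,$ this is Uhlenbeck's theorem \cite{uhlenbeck}. So assume $e \geq \epsilon_2.$ After lifting to the universal cover, we may also assume that $G$ is 2-connected.

Let $s(x) \leq 1$ be the largest radius such that $s \int_{B_s(x)} |F_B|^2 \leq \epsilon_2.$ This function is positive and 1-Lipschitz. We first show that
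\begin{equation}\label{whitneycount}
\int_{S^3} s^{-4} \leq C e.
\end{equation}
Choose points $x_j$ successively, each minimizing $s$ among the points $x$ for which $B_{s(x)}(x)$ is disjoint from the balls already chosen. Write $s_j = s(x_j).$ If $s_j < 1,$ the corresponding ball has energy $\epsilon_2 / s_j,$ and so $\sum s_j^{-1} \leq Ce.$ For each $x$ there is a $j$ with $s_j \leq s(x)$ and $d(x, x_j) \leq 2 s(x).$ Hence $s^{-4} \leq C \sum (s_j + d(\cdot, x_j))^{-4},$ and integration gives (\ref{whitneycount}).

Cover $S^3$ by balls $U_i$ of radius $s/100,$ evaluated at their centers. We may divide these into a bounded number $n_0$ of classes, so that the balls $3U_i$ within each class are disjoint. By Uhlenbeck's theorem, each $3U_i$ has a gauge in which $\int |B|^4 \leq C$ after rescaling to unit size. Any two gauges with this property differ by a map to $G$ that is bounded in $W^{1,4} \subset C^{1/4}.$

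We need the following extension property. Let $K$ be a closed subset of the unit ball in $\R^3,$ and let $u$ be a map to $G$ that is bounded in $W^{1,4}$ on a neighborhood of $K$ of fixed width. Then $u|_K$ extends over the ball with a uniform $W^{1,4}$ bound.

To see this, enclose $K$ in a union of cubes from a fixed fine grid. There are finitely many such unions. On each of them the maps $u$ are precompact in $C^0,$ so they are uniformly close to the members of a finite list of smooth maps. The latter extend over the ball because $G$ is 2-connected. Now interpolate with a cutoff in a Euclidean space containing $G,$ and project back to $G.$

Using this property, we construct by induction on $j \leq n_0$ a gauge over the union of the balls $(2 - j/n_0) U_i$ in the first $j$ classes, with a uniform rescaled $L^4$ bound on each ball. The result is a global gauge with $\int |B|^4 \leq C \int s^{-4} \leq Ce.$
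\end{proof}

\begin{cor}\label{capcor}
The connection $B$ extends over the four-ball with energy at most $C \min (e, e^{3/4}).$
\end{cor}
\begin{proof}
In the gauge of Lemma \ref{gaugelemma}, take $(1 - t/h) B$ on $[0,h] \times S^3,$ and the trivial connection for $t \geq h.$ The energy is at most
$$C \left( h^{-1} \| B \|_2^2 + h e + h \| B \|_4^4 \right).$$
Choose $h = \min (1, e^{-1/4}).$
\end{proof}

When a cap is attached to a slice in temporal gauge, the resulting connection is Lipschitz. It can be smoothed near the slice with an arbitrarily small change in energy.

\subsection{The Cwikel-Lieb-Rozenblum bound}
We need this bound with a constant independent of the connection. The proof below is that of Rumin \cite{rumin}.

\begin{lemma}\label{clrlemma}
Let $\nabla$ be a metric connection on a vector bundle over $\R^4,$ and let $0 \leq V \in L^2.$ Then $\int V |b|^2 \leq \| \nabla b \|_2^2$ on a subspace of $\dot{H}^1$ of codimension at most $C \int V^2,$ where $C$ depends only on the rank.
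\end{lemma}
\begin{proof}
By the spectral theorem, it suffices to bound the dimension $n$ of a subspace of $C_c^\infty$ on which the opposite inequality holds. Choose a basis $b_i$ for which the $\nabla b_i$ are orthonormal, and put $\varrho = \sum |b_i|^2.$

Let $\Pi_s$ be the spectral projection of $\nabla^* \nabla$ onto $[0,s].$ By Kato's inequality, the heat kernel of $\nabla^* \nabla$ is bounded by $(4 \pi t)^{-2},$ so $\mathrm{tr} \, \Pi_s(x,x) \leq C s^2.$ Bessel's inequality and a dyadic summation then give $\sum |\Pi_s b_i(x)|^2 \leq Cs.$ Therefore
$$n = \int_0^\infty \sum_i \| (1 - \Pi_s) b_i \|_2^2 \, ds \geq \int_{\R^4} \int_0^\infty \left( \sqrt{\varrho} - \sqrt{Cs} \right)_+^2 ds \, dV = c \int \varrho^2.$$
It follows that $n \leq \int V \varrho \leq C \| V \|_2 \sqrt{n}.$
\end{proof}

\begin{thebibliography}{99}

\bibitem{aj} M. F. Atiyah and J. D. S. Jones, \emph{Topological aspects of Yang-Mills theory}, Comm. Math. Phys. 61 (1978), 97--118.

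\bibitem{bgr} E. Ballico, E. Gasparim, and F. Rubilar, \emph{25 open questions about vector bundles and their moduli}, arXiv:2106.06434.

\bibitem{bl} J.-P. Bourguignon and H. B. Lawson, \emph{Stability and isolation phenomena for Yang-Mills fields}, Comm. Math. Phys. 79 (1981), 189--230.

\bibitem{bhmm} C. P. Boyer, J. C. Hurtubise, B. M. Mann, and R. J. Milgram, \emph{The topology of instanton moduli spaces. I: The Atiyah-Jones conjecture}, Ann. of Math. 137 (1993), 561--609.

\bibitem{dw} A. Dayaprema and A. Waldron, \emph{Parabolic gap theorems for the Yang-Mills energy}, arXiv:2412.21050.

\bibitem{donsurvey} S. K. Donaldson, \emph{Atiyah's work on holomorphic vector bundles and gauge theories}, arXiv:2205.08631.

\bibitem{donkron} S. K. Donaldson and P. B. Kronheimer, \emph{The Geometry of Four-Manifolds}, Oxford University Press, 1990.

\bibitem{gasparim} E. Gasparim, \emph{The Atiyah-Jones conjecture for rational surfaces}, Adv. Math. 218 (2008), 1027--1050.

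\bibitem{gl} D. Gieseker and J. Li, \emph{Irreducibility of moduli of rank-2 vector bundles on algebraic surfaces}, J. Differential Geom. 40 (1994), 23--104.

\bibitem{gny} A. Grigor'yan, Y. Netrusov, and S.-T. Yau, \emph{Eigenvalues of elliptic operators and geometric applications}, Surveys in Differential Geometry IX, International Press, 2004, 147--217.

\bibitem{hm} J. C. Hurtubise and R. J. Milgram, \emph{The Atiyah-Jones conjecture for ruled surfaces}, J. Reine Angew. Math. 466 (1995), 111--143.

\bibitem{kirwan} F. Kirwan, \emph{Geometric invariant theory and the Atiyah-Jones conjecture}, The Sophus Lie Memorial Conference (Oslo, 1992), Scandinavian University Press, 1994.

\bibitem{lebrun} C. LeBrun, \emph{Explicit self-dual metrics on $\mathbb{CP}_2 \# \cdots \# \mathbb{CP}_2$}, J. Differential Geom. 34 (1991), 223--253.

\bibitem{ogrady} K. G. O'Grady, \emph{Moduli of vector bundles on projective surfaces: some basic results}, Invent. Math. 123 (1996), 141--207.

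\bibitem{pr} M. Petrache and T. Rivi\`ere, \emph{Global gauges and global extensions in optimal spaces}, Anal. PDE 7 (2014), 1851--1899.

\bibitem{rumin} M. Rumin, \emph{Spectral density and Sobolev inequalities for pure and mixed states}, Geom. Funct. Anal. 20 (2010), 817--844.

\bibitem{taubesindex} C. H. Taubes, \emph{Stability in Yang-Mills theories}, Comm. Math. Phys. 91 (1983), 235--263.

\bibitem{taubesconn} C. H. Taubes, \emph{Path-connected Yang-Mills moduli spaces}, J. Differential Geom. 19 (1984), 337--392.

\bibitem{taubesstable} C. H. Taubes, \emph{The stable topology of self-dual moduli spaces}, J. Differential Geom. 29 (1989), 163--230.

\bibitem{tian} Y. Tian, \emph{The Atiyah-Jones conjecture for classical groups and Bott periodicity}, J. Differential Geom. 44 (1996), 178--199.

\bibitem{uhlenbeck} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982), 31--42.

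\bibitem{instantons} A. Waldron, \emph{Instantons and singularities in the Yang-Mills flow}, Calc. Var. Partial Differential Equations 55 (2016); arXiv:1402.3224.

\bibitem{lte} A. Waldron, \emph{Long-time existence for Yang-Mills flow}, Invent. Math. 217 (2019), 1069--1147; arXiv:1610.03424.

\end{thebibliography}

\end{document}
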